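# Canted order and the Kosterlitz-Thouless phase of the imbalanced quantum antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the imbalanced quantum Heisenberg antiferromagnet has canted long-range order in three dimensions and a Kosterlitz-Thouless phase in two. The proof covers any nonzero imbalance short of saturation, provided the spin per site is large enough. It gives the order parameter and the decay exponent to leading order. If each site holds many spin-1/2 atoms, the mean-field phase diagram becomes exact.

*Introduction.* — A two-component Fermi gas in a deep optical lattice realises a Heisenberg antiferromagnet whose magnetisation is chosen by the experimenter. Koetsier, van Liere and Stoof [1] worked out the consequences of this population imbalance. For a magnetisation $m_z$ per atom and $z$ neighbours, their mean-field theory gives a canted phase below
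$$k_BT_c=\frac{Jzm_z}{2\,\mathrm{artanh}(2m_z)}.\tag{1}$$
In two dimensions they argued that merons produce a Kosterlitz-Thouless transition instead, and they estimated its temperature from a related classical model. Quantum Monte Carlo work supports this picture [2].

Rigorous results have concerned the balanced system. There, reflection positivity yields Néel order [3], recently also for spin 1/2 on the square lattice [4], and the order survives weakly nonuniform couplings [5]. Imbalance destroys reflection positivity, on which the large-spin method of Ref. [6] also rests. Recent proofs that do without it treat the ferromagnet and the dilute Bose gas [7]. The Kosterlitz-Thouless phase is established for classical spins [8], including independently diluted lattices [9] and the easy-plane Heisenberg model [10]. We know of no published proof of either phase for the imbalanced quantum antiferromagnet.

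In this Letter we establish both phases at large spin, down to arbitrarily low temperature. We bound the quantum correlation from below by that of a classical Villain model with rare but dependent defects. We then show that this model keeps its order, which in two dimensions requires a new multiscale argument.

*Phase diagram* — We work on the periodic lattice $(\mathbb Z/L\mathbb Z)^d$, with $L\ge4$ even and $z=2d$. The Hamiltonian is
$$H=J_N\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y-B\sum_xS^3_x ,$$
where each bond is counted once. As in Ref. [1], $B$ is a Lagrange multiplier. It fixes $\langle S_x^3\rangle=\mu N$. We treat two models together.

- **Model I.** Each site carries one spin $S=N$, and $J_N=J$. We set $\sigma_*=1$.
- **Model II.** Each site holds $2N$ spin-1/2 atoms with total spin $\mathbf S_x$, and $J_N=J/2N$. We let $\sigma_*$ be the largest solution of $\sigma=\tanh(zJ\sigma/4k_BT)$.

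In model II we have $\mu=2m_z$, and $\mu<\sigma_*$ is precisely the condition $T<T_c$ of Eq. (1). Define the staggered transverse correlation and its mean-field value by
$$\Gamma(x,y)=(-1)^{x-y}\langle S^1_xS^1_y+S^2_xS^2_y\rangle,\qquad n^2=N^2(\sigma_*^2-\mu^2).$$
We fix an arbitrary $a>0$ and assume in both theorems that $a\le\mu\le\sigma_*-a$.

**Theorem 1.** *Let $d\ge3$ and $\varepsilon>0$. There are $c_0>0$ and $N_0$, depending only on $a,d,\varepsilon$, such that for $N\ge N_0$ and $0<k_BT\le c_0J_NN^2$,*
$$(1-\varepsilon)n^2\le\Gamma(x,y)\le(1+\varepsilon)n^2$$
*for all $L$ and all $x\neq y$.*

In model II the temperature condition holds automatically for large $N$. The canted phase therefore reaches every point with $m_z>0$ below the curve (1). The converse holds in the following sense.

**Proposition.** *In model II, fix $d\ge2$, $T>0$ and $\mu\in[\sigma_*,1)$. Then $\Gamma(x,y)/N^2\to0$ as $N\to\infty$, uniformly in $L,x,y$.*

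Equation (1) is thus the exact boundary of the order parameter in this limit.

*Merons* — In two dimensions the order becomes algebraic. Let $r=|x-y|$ be the distance in the maximum norm, and put
$$\eta=\frac{k_BT}{2\pi J_Nn^2}.$$

**Theorem 2.** *Let $d=2$ and $\varepsilon,\eta_0>0$. There are $c_0(a,\varepsilon)>0$ and $N_0(a,\varepsilon,\eta_0)$ such that for $N\ge N_0$ and $0<k_BT\le c_0J_NN^2$,*
$$(1-\varepsilon)\,n^2\,r^{-(1+\varepsilon)\eta-\eta_0}\le\Gamma(x,y)\le3N^2\,r^{-(1-\varepsilon)\eta}$$
*for all $L$ and all $x\ne y$.*

For $k_BT>2zJ_NN^2$ the correlation decays exponentially, as we also show. Model I therefore passes from algebraic to exponential decay at a temperature of order $JS^2$. In model II the algebraic phase fills the whole region below the curve (1) as $N\to\infty$. The strong suppression estimated in Ref. [1] for one atom per site thus disappears in this limit.

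Merons enter the proof in two ways. Regions where the spins leave their canted direction, as in a meron core, are cut out as defects. The vorticity is dual to the integrality of the spin transferred across a bond, and we remove that constraint one length scale at a time.

*Outlook and conclusions* — Both phases predicted in Ref. [1] exist in the quantum model, with the spin-wave order parameter and exponent at leading order. We have not reached one spin 1/2 per site. The threshold $N_0$ is not explicit, and it depends on the distance from balance and from saturation. We also prove nothing about the critical behaviour, or about true long-range order in the two-dimensional ground state. The comparison with the Villain model uses no reflection symmetry, so it may apply to other magnets free of a sign problem.

*Methods* — Put $\mathbf s_x=\mathbf S_x/N$, $u_x=s_x^3$ and $\sigma_x=S_x/N$, where $S_x(S_x+1)=\mathbf S_x^2$. Put also $\beta=J_NN^2/k_BT$ and $B=2zJ_NNb$. Rotating one sublattice by $\pi$ about the third axis turns $H/J_NN^2$ into
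$$h=\sum_{\langle xy\rangle}\Big[u_xu_y-\tfrac12(s_x^+s_y^-+s_x^-s_y^+)\Big]-2zb\sum_xu_x .$$
Then $\Gamma(x,y)=N^2\langle s_x^+s_y^-\rangle$ for $x\ne y$. We take $N\ge2$, so that $\|s^\pm_x\|^2\le2$.

We first work at fixed $b\in[a,\sigma_*-a]$ and write
$$\rho_*=\sqrt{\sigma_*^2-b^2}\ge a,\qquad v_x=(u_x-b)^2+(\sigma_x-\sigma_*)^2,\qquad V_\Lambda=\sum_{x\in\Lambda}v_x .$$
In model II let $t=k_BT/J$, so that $\beta=N/2t\ge2N/z$. In model I let $t=0$. The entropy of the distribution $(1\pm\sigma)/2$ is denoted by $\mathfrak s(\sigma)$. Constants $c,C$ depend only on $a$ and $d$.

**1. The spins stay close to their canted value.**

**Lemma 1.** *There is $c_1>0$ such that for every $\varepsilon>0$, all sufficiently large $N$ and $\beta$, and every set of sites $\Lambda$,*
$$\mathrm{Tr}\,e^{-\beta(h-c_1V_\Lambda)}\le e^{\beta\varepsilon|\Lambda|}\,\mathrm{Tr}\,e^{-\beta h}.$$

*Proof.* Write classical spins with a common azimuth as $p_x=(\rho_x,u_x)$, with $\rho_x\ge0$ and $|p_x|=\sigma_x$. Let $p_*=(\rho_*,b)$. Up to a constant, their energy minus $4t\sum\mathfrak s(\sigma_x)$ equals $\sum e_{xy}+\sum w(\sigma_x)$, where
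$$e_{xy}=\tfrac12(\rho_x-\rho_y)^2+\tfrac12(u_x+u_y-2b)^2,\qquad w(\sigma)=-\tfrac z2\sigma^2-4t\,\mathfrak s(\sigma).$$

In model II we have $w'(\sigma)=4t\,\mathrm{artanh}\,\sigma-z\sigma$. The power series of artanh gives $|w'|\ge(z-4t)\sigma|\sigma^2/\sigma_*^2-1|$, and hence $w(\sigma)-w(\sigma_*)\ge c(\sigma-\sigma_*)^2$.

The identity
$$\sigma_x^2-\sigma_y^2=(\rho_x-\rho_y)(\rho_x+\rho_y)+(u_x-u_y)(u_x+u_y)$$
controls $u_x-u_y$, because $b\ge a$. This controls $u_x-b$, and then $\rho_x-\rho_*$, because $\rho_*\ge a$. In both models we obtain
$$c|p_x-p_*|^2\le e_{xy}+w(\sigma_x)+w(\sigma_y)-2w(\sigma_*),\qquad e_{xy}\le|p_x-p_*|^2+|p_y-p_*|^2.\tag2$$

Let $\Delta_i$ be the set of sites within graph distance $i$ of $\Lambda$, and fix $R$. Replace the spins in $\Delta=\Delta_R$ by classical vectors, leaving the others quantum. The Berezin-Lieb inequalities [11] bound the full trace from below and above by integrals of the remaining trace over the classical directions. They use the lower and upper symbols respectively, with the same prefactor $2S_x+1$ per site. Both symbols differ from the classical expression by $O(|\Delta|/N)$ in norm. In model II we also sum over the sectors $S_x$, which have dimension $\exp[2N\mathfrak s(\sigma_x)+O(\log N)]$.

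Aligning all classical azimuths can only increase the remaining trace. Indeed, it lowers the classical bond energies and replaces each off-diagonal element of $-h$ by a nonnegative number of at least the same modulus. For aligned vectors $p$, let $F(p)$ be the free energy of the remaining trace minus $4t\sum_\Delta\mathfrak s(\sigma_x)$. In the lower bound, keep only the nearest sectors and the directions within $\beta^{-1/2}$ of a minimiser of $F$. This gives
$$\frac1\beta\log\frac{\mathrm{Tr}\,e^{-\beta(h-c_1V_\Lambda)}}{\mathrm{Tr}\,e^{-\beta h}}\le\max_p\,[c_1V_\Lambda(p)-F(p)]+\min F+o(1)|\Delta|\tag3$$
as $N,\beta\to\infty$.

Let $U_i=\sum_{\Delta_i}|p_x-p_*|^2$, so that $V_\Lambda\le2U_0$. For $1\le i<R$, replacing $p$ by $p_*$ on $\Delta_i$ changes only classical terms. By (2), it lowers $F$ by at least $c_2U_i-z(U_{i+1}-U_i)$, for some $c_2>0$. Take $c_1=c_2/4$.

If no $i$ gave a gain of at least $c_1V_\Lambda-\varepsilon|\Lambda|/2$, then
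$$U_{i+1}\ge(1+c_2/2z)\,U_i+\varepsilon|\Lambda|/2z\qquad(1\le i<R).$$
For large $R=R(\varepsilon)$ this contradicts $U_R\le4(2R+1)^d|\Lambda|$. The right side of (3) is therefore at most $\varepsilon|\Lambda|/2+o(1)(2R+1)^d|\Lambda|$. ∎

By convexity, Lemma 1 gives $\langle v_x\rangle\le\varepsilon/c_1$. The magnetisation is continuous and increasing in $b$. Using $a/2$ in place of $a$, the multiplier for a given $\mu$ is thus $b=\mu+o(1)$, and it suffices to work at fixed $b$. The upper bound of Theorem 1 follows from Cauchy-Schwarz and $|\mathbf s^\perp_x|^2=\sigma_x^2+\sigma_x/N-u_x^2$.

**2. An inequality for Gaussian sums.**

Give real flows $j$ on the edges the norm $\|j\|^2=\kappa^{-1}\sum_ej_e^2$. For a measure $\nu$ on flows, put $Z_\nu(f)=\int e^{-\|j+f\|^2/2}d\nu(j)$. For a closed subgroup $M$ with its Haar measure, put $G_M(f)=Z_M(f)/Z_M(0)$.

Regev and Stephens-Davidowitz [12] proved that, for a lattice $M$,
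$$Z_M(f)^2Z_M(g)^2\le Z_M(0)^2\,Z_M(g+f)\,Z_M(g-f).$$
Their argument is short. The substitution $(j,j')\to(j+j',j-j')$ gives
$$Z_M(g)Z_M(f)=\sum_{k\in M/2M}y_k(g+f)\,y_k(g-f),\qquad y_k(f)=\sum_{j\in k}e^{-\|j+f\|^2/4},$$
and one applies Cauchy-Schwarz.

The inequality extends to closed subgroups by integrating out the connected component. Decomposing into cosets and using the arithmetic-geometric mean inequality, we obtain
$$Z_\nu(f)+Z_\nu(-f)\ge2\,G_M(f)\,Z_\nu(0)\quad\text{for every }M\text{-invariant }\nu.\tag4$$
In particular, $G_M(f)$ increases with $M$, and $G_M(f)\ge e^{-\|f\|^2/2}$. This monotonicity was applied to height functions in Ref. [13].

Let $q_{xy}$ denote a unit source at $x$ and a unit sink at $y$. For a set of sites $X$, sum $e^{-\|j\|^2/2}$ over the integer flows that vanish on all edges touching $X$. Let $G_X(x,y)$ be the sum with divergence $q_{xy}$, divided by the sum with divergence zero. This is the correlation $\langle\cos(\phi_x-\phi_y)\rangle$ of the Villain model with those edges deleted.

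Call a random set $X$ *$p$-rare* if $\mathbb P(\Lambda\subset X)\le p^{|\Lambda|}$ for every $\Lambda$. Unions of boundedly many $p$-rare sets, and their neighbourhoods of bounded radius, are $p'$-rare with $p'\to0$ as $p\to0$. To see this, pass to a well-separated subset of $\Lambda$ and sum over the boundedly many witnesses of each point.

**3. From world lines to the Villain model.**

**Lemma 2.** *For every $p\in(0,1)$ there is $K_0$ with the following property. If $K_0\le K\le\beta$ and $N\ge N_0(K)$, there are a $p$-rare set $X$ and a coupling $\kappa\ge(1-p)K\rho_*^2$ such that*
$$\langle s_x^+s_y^-\rangle\ge(1-p)\,\rho_*^2\;\mathbb E\,G_X(x,y).$$
*The threshold $N_0(K)$ is bounded on bounded ranges of $K$.*

*Proof.* Expand $\mathrm{Tr}\,e^{-\beta h}$ in world lines $M_x(\tau)=Nu_x(\tau)$. All weights are nonnegative, so they define a probability measure. We examine the time window $[0,K]$. Let $\omega_e$ be the hops on edge $e$ in the window, $k_e$ their number and $j_e$ their net flux.

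We choose, in this order, a large $\alpha$, a small $\delta$, a large $K$, a large $k_0$ and a large $N$. Take $\delta_0>0$ so that $v_x\le\delta_0$ implies $|\rho_x/\rho_*-1|\le\delta$, where $\rho_x^2=\sigma_x^2-u_x^2$.

*Typical sites.* For Hermitian $A,A'$, the Trotter formula and Hölder's inequality give $\|e^{A+iA'}\|_q\le\|e^A\|_q$ in every Schatten norm. Writing $\mathrm{Re}\,Y$ for the Hermitian part of $Y$, we get
$$\frac{|\mathrm{Tr}\,e^{-(\beta-K)h}e^{-K(h-Y)}|}{\mathrm{Tr}\,e^{-\beta h}}\le\left(\frac{\mathrm{Tr}\,e^{-\beta(h-\mathrm{Re}\,Y)}}{\mathrm{Tr}\,e^{-\beta h}}\right)^{K/\beta}.\tag5$$
Let $Y$ multiply the hop weights on a set $E$ of edges by $e^\lambda$, or by $e^{\pm\lambda}$ according to direction. Then
$$\mathbb E\,e^{\lambda\sum_Ek_e}\le e^{2K(e^\lambda-1)|E|},\qquad\mathbb E\,e^{\lambda\sum_E\pm j_e}\le e^{2K(\cosh\lambda-1)|E|}.$$
We also use (5) with $Y=c_1V_\Lambda$, together with Lemma 1. Markov's inequality now gives three rare sets:

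- the edges with $k_e>5K$, which are $e^{-K}$-rare;
- the edges with $|j_e|>\alpha\sqrt K$, which are $2e^{-\alpha^2/8}$-rare;
- the sites with $v_x(\tau)>\delta_0/2$ throughout the window, which are $e^{-c_1\delta_0K/4}$-rare.

Call a site *typical* if it neither belongs to nor touches these sets. Call it *regular* if $v_x(0)\le\delta_0$ and $|M_x(K)-M_x(0)|\le5zK$. For large $N$, typical sites are regular.

*The weight in the window.* Fix everything outside the window, including $M(0)$, $M(K)$ and the sectors. Let $\rho_x$ be its value at time $0$ if $x$ is regular, and $1$ otherwise. On $e=\langle xy\rangle$, let $\pi_e$ be the law of independent Poisson hops in the two directions, each with mean number $\lambda_e/2$, where $\lambda_e=K\rho_x\rho_y$. The weight is a constant times $\prod_e\pi_e(d\omega_e)\prod_xF_x$, with
$$F_x=\chi_x\prod_{\text{hops at }x}\frac{\text{matrix element of }s_x^\pm}{\rho_x}\;\exp\Big\{-\!\int_0^K\![u_x(\tau)-u_x(0)]\Big[\sum_{y\sim x}\tfrac{u_y(\tau)+u_y(0)}2-2zb\Big]d\tau\Big\}.$$
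Here $\chi_x$ is the indicator that the world line at $x$ ends at $M_x(K)$. We truncate $u_y$ to $[-1,1]$, which changes no nonzero weight.

Call $\omega_e$ *admissible* if $k_e\le k_0$, or if it is *evenly spread*. The latter means that all hops have the same direction and one lies in each of $k_e$ equal subintervals. In either case the flux up to time $\tau$ is within $2k_0$ of $j_e\tau/K$.

Suppose that $x$ is regular, its edges are admissible and $\chi_x=1$. Then $|M_x(\tau)-M_x(0)|$ is bounded independently of $N$, however large the fluxes are. Consequently
$$|\log F_x|\le\zeta\Big(1+\sum_{e\ni x}k_e\Big),\qquad\zeta=C(K,k_0)/N.$$
Hence, in all cases,
$$F_x\ge F_x^0:=\chi_x\,\mathbf 1_{x\text{ regular}}\;e^{-\zeta}\prod_{e\ni x}e^{-\zeta k_e}\mathbf 1_{\omega_e\text{ admissible}}.\tag6$$
This holds whatever the other world lines do. It also holds if the world line at $x$ starts from $M_x(0)\pm1$, with $\chi_x$ adjusted and the reference values $u_x(0),\rho_x$ unchanged.

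*Extracting a Gaussian.* Take an edge between regular sites and put $\kappa=(1-\delta)^3K\rho_*^2\le(1-\delta)\lambda_e$. Under $\pi_e$ the flux has law $P(j)=e^{-\lambda_e}I_j(\lambda_e)$. The Bessel bound $I_{k+1}(\lambda)/I_k(\lambda)\ge e^{-(k+1)/\lambda}$ [14] gives, for large $K$,
$$P(j)\ge(1-\delta)P(0)\,e^{-j^2/2\kappa}\quad\text{for all }j.$$

Let $m_e(j)\le P(j)$ be the $\pi_e$-integral of $e^{-2\zeta k_e}$ over admissible configurations of flux $j$. For $|j|$ beyond some $j_0(K)$, the evenly spread ones alone give
$$m_e(j)\ge e^{-\lambda_e}(\lambda_e/4|j|)^{|j|}\ge e^{-j^2/2\kappa}.$$
For $|j|\le j_0$ we have $m_e(j)\ge(1-\delta)P(j)$, once $k_0\ge5K$ and then $N$ are large. Therefore
$$\theta_e(j):=(1-\delta)^2P(0)\,e^{-j^2/2\kappa}/m_e(j)\le1\quad\text{for all }j.$$
The local central limit theorem gives $\theta_e(j)\ge1-C(1+\alpha^2)\delta$ for $|j|\le\alpha\sqrt K$ and large $K$. On all other edges we set $\theta_e=0$.

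*Conditioning.* Given the world lines, independently declare each site open with probability $F_x^0/F_x$, and each edge open with probability $\theta_e(j_e)$. Call an edge *free* if it is open and all sites within distance one of its endpoints are open. Let $X$ be the set of sites touching an edge that is not free. Typical sites, and edges between them, are open with probability close to one. So $X$ is $p$-rare for suitable parameters.

Condition on the data outside the window, on all open and closed marks, and on the hops on edges that are not free. The weights $F_x-F_x^0$ of the closed sites are then fixed. Each free edge contributes $m_e(j_e)\theta_e(j_e)\propto e^{-j_e^2/2\kappa}$. The total weight of the conditioning is therefore a constant times $Z(q)$. Here $Z(q)$ is the Gaussian sum over integer flows on the free edges with a prescribed divergence $q$.

Now insert $s_x^+s_y^-$ at time $0$ and make the same expansion. By (6), all terms remain nonnegative. Keep only the conditionings in which $x$ and $y$ touch free edges. No closed site is then adjacent to $x$ or $y$, so the constant is unchanged, while $q$ is shifted by $q_{xy}$. The two inserted matrix elements are each at least $(1-2\delta)\rho_*$.

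The operator $s_x^-s_y^+$ has the same expectation and gives the opposite shift. Averaging the two,
$$\langle s_x^+s_y^-\rangle\ge(1-2\delta)^2\rho_*^2\;\mathbb E\,\frac{Z(q+q_{xy})+Z(q-q_{xy})}{2Z(q)}.$$
By (4) and monotonicity, the ratio is at least $G_X(x,y)$, whatever the background $q$ is. ∎

**4. Three and more dimensions.**

**Lemma 3.** *Let $d\ge3$ and $\varepsilon>0$. If $\kappa$ is large and $p$ is small, every $p$-rare $X$ satisfies $\mathbb E\,G_X(x,y)\ge1-\varepsilon$.*

*Proof.* We use unpredictable paths, in the spirit of Ref. [15]. Let $\gamma,\gamma'$ be independent, identically distributed elements of a coset $f+M$ of a lattice. Then $Z_M(0)=\sum_{j\in f+M}\mathbb E\,e^{-\|j-\gamma\|^2/2}$. Apply Cauchy-Schwarz with weight $e^{-\|j\|^2/2}$, and use
$$\|j\|^2-\|j-\gamma\|^2-\|j-\gamma'\|^2=2\langle\gamma,\gamma'\rangle-\|j-\gamma-\gamma'\|^2 .$$
The result is
$$G_M(f)\ge\big(\mathbb E\,e^{\langle\gamma,\gamma'\rangle}\big)^{-1/2}.\tag7$$

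The spin representation shows that $(1-\mathbb E\,G_X)^{1/2}$ obeys the triangle inequality. For neighbours outside $X$ we have $G_X\ge e^{-1/2\kappa}$. It therefore suffices to treat $y=x+2k\mathbf e_1$ with $2k\le L/2$.

We need two facts from Ref. [16]. First, there is a process on $\mathbb Z$ with steps $\pm1$ for which the conditional probability of any value $i$ steps ahead is at most $Ci^{-2/3}$. Second, if such conditional probabilities are summable, the number of coincidences with any fixed sequence has a uniform exponential tail.

The second fact applies to a pair $W_i\in\mathbb Z^2$ of independent copies started at zero. Let $\gamma$ visit the points $x+(i,W_{\min(i,2k-i)},0,\dots)$ for $0\le i\le2k$, with three unit steps between visits. Then $|\gamma\cap(\gamma'+v)|$ has an exponential tail, uniformly in $v$, $k$ and $L$.

Consider the clusters of $X$ under adjacency at maximum-norm distance one. With probability tending to one as $p\to0$, none has $L/4$ or more sites, and none contains or encloses $x$ or $y$. On this event the clusters lift to finite clusters in $\mathbb Z^d$. The exterior boundary of each is nearest-neighbour connected [17] and lies outside $X$. Reroute $\gamma$ along the boundaries of the clusters it meets, and erase loops. This gives a path $\tilde\gamma$ avoiding $X$.

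Now group $X$ into clusters $\mathcal C$ under adjacency at distance at most two. Their unit neighbourhoods $\bar{\mathcal C}$ are disjoint, so
$$|\tilde\gamma\cap\tilde\gamma'|\le O:=|\gamma\cap\gamma'|+\sum_{\bar{\mathcal C}\text{ meets }\gamma\text{ and }\gamma'}3^d|\mathcal C| .$$
There are at most $C^i$ possible clusters of size $i$ through a given site. A cluster whose neighbourhood contains $u$ and $u'$ has size at least $(1+|u-u'|)/3$. Summing over families of disjoint clusters and using rarity gives, for $\kappa\ge1$,
$$\mathbb E_X\,e^{O/\kappa}\le\exp\sum_v\alpha_v\,|\gamma\cap(\gamma'+v)|,\qquad\alpha_v=\kappa^{-1}\mathbf 1_{v=0}+p_1^{1+|v|},$$
where $p_1\to0$ as $p\to0$.

The sum $\sum_v\alpha_v$ is small. By convexity and the uniform exponential tail, $\mathbb E\,e^{O/\kappa}\to1$ as $\kappa\to\infty$ and $p\to0$. Apply (7) to $\tilde\gamma,\tilde\gamma'$ and use $s^{-1/2}\ge1-(s-1)/2$. ∎

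Lemmas 2 and 3, with a fixed large $K$, prove the lower bound of Theorem 1.

**5. Two dimensions.**

The defects are not known to be dominated by independent percolation, so Ref. [9] does not apply. The following argument uses a hierarchy of scales as in Ref. [8], but replaces the charge expansion by inequality (4).

Let $A$ be a set of faces and $E$ a set of *blocked* edges. Let $M(A,E)$ be the group of real divergence-free flows that vanish on $E$ and have integer flux across

- every closed dual path, and
- every dual path with both ends in $A$.

The flows with these properties and divergence $q_{xy}$ form either a coset $f+M$ or the empty set. Put $G(A,E)=G_M(f)$ or $0$ accordingly. It decreases when $A$ or $E$ grows. It equals $G_X(x,y)$ when $A$ contains all faces and $E$ consists of the edges touching $X$.

For a function $g$ on faces, let $\nabla g$ be the flow whose flux across each dual edge is the increment of $g$.

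**Lemma 4.** *Let the faces of $I\subset A$ be joined by dual paths that cross only blocked edges. Let $g=1$ on $I$, $g=0$ on $A\setminus I$, and $\nabla g=0$ on $E$. Let $E'$ contain $E$ and the support of $\nabla g$, and put $\xi=\sum_{k\ne0}e^{-2\pi^2k^2/\|\nabla g\|^2}$. If $2\xi\le p\le1$, then*
$$G(A,E)\ge(1-p)\,G(A\setminus I,E)+p\,G(A,E').$$

*Proof.* If $I=A$, removing $I$ does not change the group, and monotonicity suffices. Otherwise let $M=M(A,E)$ and $M^+=M(A\setminus I,E)$. Let $\chi(j)\in\mathbb R/\mathbb Z$ be the flux across a dual path from $A\setminus I$ to $I$. Then $M$ is the kernel of $\chi$ in $M^+$. Moreover, $M^+$ contains $\mathbb R\nabla g$, and $\chi(j+s\nabla g)=\chi(j)+s$. In particular, the two cosets are either both empty or both nonempty.

Poisson summation along these lines gives, up to a factor independent of $f$,
$$Z_M(f)=\int_{M^+}e^{-\|j+f\|^2/2}\;\vartheta\Big(\chi(j)-\frac{\langle j+f,\nabla g\rangle}{\|\nabla g\|^2}\Big)\,dj,\qquad\vartheta(s)=\sum_ke^{-2\pi^2k^2/\|\nabla g\|^2}e^{2\pi iks}.$$
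Write $\vartheta=(1-\xi)+\vartheta_1$, where $0\le\vartheta_1\le2\xi$. At $f=0$, the term $\vartheta_1$ carries a fraction $p'\le2\xi$ of the total. The constant term contributes $(1-p')G(A\setminus I,E)$ to $G(A,E)$.

If $G(A,E')>0$, choose $f$ in the coset belonging to $(A,E')$, so that $\langle f,\nabla g\rangle=0$. The term $\vartheta_1$ is then $Z_\nu(f)$ for an even, $M(A,E')$-invariant measure $\nu$. By (4), it contributes at least $p'G(A,E')$. Finally, we may increase $p'$ to $p$, because $G(A\setminus I,E)\ge G(A,E')$. ∎

We read Lemma 4 as the toss of an independent coin. With probability $1-p$ the integer constraint at $I$ is removed. Otherwise the coin *fails*, and more edges are blocked. The expectation of $G$ does not increase under this operation.

**Lemma 5.** *Let $d=2$ and $\varepsilon>0$. If $\kappa$ is large and $p$ is small, every $p$-rare $X$ satisfies*
$$\mathbb E\,G_X(x,y)\ge(1-\varepsilon)\,r^{-(1+\varepsilon)/(2\pi\kappa)}.$$

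*Proof.* Choose a large $\ell_0$ and put $\ell_{k+1}=\ell_k^{3/2}$. Constants in this proof do not depend on $\ell_0$. Let $Q(c,\ell)$ be the square of half-side $\ell$ centred on the face $c$. To block it means to block the edges whose duals lie in it.

At level $k$, the constrained faces will form a set $A_k$. The blocked squares will be $Q(c,\ell_k)$ for $c\in A_k$, and $Q(c,12\ell_i)$ for $c\in D_i$, $i<k$. Here $D_i\subset A_i$ will be an $\ell_{i+1}$-separated set. We shall maintain the bound
$$\mathbb P(\Lambda\subset A_k)\le\ell_k^{-8|\Lambda|}\quad\text{whenever the points of }\Lambda\text{ are more than }10\ell_k\text{ apart.}\tag8$$

*Level zero.* Put every face with a corner in $X$ into $A_0$, and block its square. Treat the other faces $c$ in turn. If $c$ has a blocked edge, its constraint follows from one at $A_0$ and can be dropped. Otherwise apply Lemma 4 with $g=\mathbf 1_c$, so that $\|\nabla g\|^2=4/\kappa$, and with failure probability $\ell_0^{-8}/2$. On failure, put $c$ into $A_0$ and block its square. For small $p$ and large $\kappa$, this gives (8) at $k=0$.

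*Collapsing the blocked squares.* Define a map $\Phi_i$ of the continuous torus by
$$\Phi_i(c+v)=c+\big(2-26\ell_i/|v|\big)_+\,v\qquad(c\in D_i,\ |v|\le26\ell_i),$$
and let it be the identity elsewhere. It is 2-Lipschitz and collapses each $Q(c,13\ell_i)$ to a point.

The composition $\Phi=\Phi_{k-1}\circ\dots\circ\Phi_0$ moves points by at most $\ell_k/2$. It is constant on every $Q(c,12\ell_i)$ with $c\in D_i$, $i<k$. It stretches the dual edge with midpoint $v$ by at most $2^{\iota(v)}$, where $\iota(v)$ counts the levels $i<k$ with $\mathrm{dist}(v,D_i)\le27\ell_i$.

In a square of half-side at least $\ell_{i+1}$, the $27\ell_i$-neighbourhood of $D_i$ is covered by squares of half-side $27\ell_i$ that occupy an area fraction at most $C/\ell_i$. Expand $4^\iota$ over sets of levels, and apply this bound from the highest level downwards. The mean of $4^\iota$ over any square of half-side at least $\ell_k$ is then at most
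$$C\prod_i(1+C/\ell_i)\le C.\tag9$$

*From level $k$ to level $k+1$.* Write $\ell=\ell_k$ and $\ell'=\ell_{k+1}$, and suppose $\ell'\le L/10$. Call $c\in A_k$ *isolated* if no point of $A_k$ lies at a distance in $(10\ell,\ell']$ from it. Choose a maximal family of isolated points more than $10\ell$ apart. They are then more than $\ell'$ apart.

For each chosen $c$, block $Q(c,12\ell)$ and let $I=A_k\cap Q(c,10\ell)$. Let $g_0$ equal $1$ for $|v-c|\le13\ell$ and $0$ for $|v-c|\ge\ell'/4$, with logarithmic interpolation between. The function $g=g_0\circ\Phi$ meets the hypotheses of Lemma 4. It is supported in $Q(c,\ell'/3)$, so different chosen points do not interfere.

Since $|\nabla g_0|\le C/(|v-c|\log\ell)$, summing (9) over dyadic shells gives
$$\|\nabla g\|^2\le\frac C{\kappa\log\ell}.$$
For large $\kappa$ we may therefore take the failure probability to be $\ell^{-4}/2$.

On success, put $c$ into $D_k$. On failure, put $c$ into $A_{k+1}$; its constraint implies those on the rest of $I$. Points of $A_k$ that lie in no set $I$ are not isolated, and they also go into $A_{k+1}$. Finally, block $Q(c,\ell')$ for all $c\in A_{k+1}$.

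Each point of $A_{k+1}$ lies in $A_k$. In addition, either its coin failed, or it has a partner in $A_k$ at a distance in $(10\ell,\ell']$. If the points of $\Lambda$ are more than $10\ell'$ apart, then they and their partners are more than $10\ell$ apart. Hence
$$\mathbb P(\Lambda\subset A_{k+1})\le\big[\ell^{-8}\big(5\ell'^2\ell^{-8}+\ell^{-4}/2\big)\big]^{|\Lambda|}\le\ell'^{\,-8|\Lambda|},$$
which proves (8) at the next level.

*The final flow.* Stop at the first $k$ with $\ell_{k+1}>L/10$. Let $\mathcal G$ be the event that $A_k$ is empty and that $x$ and $y$ are farther than $100\ell_i$ from $D_i$ for every $i$. By (8),
$$\mathbb P(\mathcal G)\ge1-C\ell_0^{-5}.$$
On $\mathcal G$ we have $|\Phi(v)-v|\le\frac12\,\mathrm{dist}(v,\{x,y\})$ for all $v$.

Choose a map $\Theta$ from the torus, with $x$ and $y$ removed, to $\mathbb R/\mathbb Z$. Let it equal $\arg(v-x)/2\pi$ within $r/10$ of $x$ and $-\arg(v-y)/2\pi$ within $r/10$ of $y$. Elsewhere let its gradient be $O(1/r)$, and let it be constant outside the $r/5$-neighbourhood of the segment $xy$.

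Let $f$ be the flow of increments of $\Theta\circ\Phi$ along dual edges. On $\mathcal G$ it has divergence $q_{xy}$, vanishes on blocked edges, and has integer flux across closed dual paths. Thus $G\ge e^{-\|f\|^2/2}$.

Edges with $\iota=0$ contribute at most $\pi^{-1}\log r+C$ to $\sum f_e^2$. On the others, $|f_e|\le C\,2^\iota/\mathrm{dist}(v,\{x,y\})$, and $f_e$ vanishes beyond distance $Cr$. By (8),
$$\mathbb E[4^\iota;\iota\ge1]\le C\sum_i4^i\ell_i^{-6}\le C\ell_0^{-6}.$$
Therefore
$$\mathbb E\Big[\sum_ef_e^2\,\Big|\,\mathcal G\Big]\le(1+C\ell_0^{-5})\,(\pi^{-1}\log r+C).$$
Jensen's inequality completes the proof, on taking first $\ell_0$ and then $\kappa$ large. ∎

Apply Lemmas 2 and 5 with $K=\min(\beta,K_1)$, where $K_1=\max\{K_0,\,1/(a^2\eta_0)\}$. Since $1/(2\pi\beta\rho_*^2)=(1+o(1))\eta$, this proves the lower bound of Theorem 2.

**6. Upper bounds.**

*Algebraic decay.* Following Ref. [18], conjugate by $\exp\sum_w\varphi_wS_w^3$ with real $\varphi$. The Hermitian part of $h$ is lowered by at most $\sum_w\alpha_w|\mathbf s_w^\perp|^2$, where $\alpha_w=\frac12\sum_{e\ni w}(\cosh\nabla_e\varphi-1)$. For large $N$,
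$$|\mathbf s_w^\perp|^2\le\rho_*^2+3\varepsilon+v_w/\varepsilon.$$
By convexity, Lemma 1 extends from sets $\Lambda$ to weights in $[0,1]$. Apply it with tolerance $c_1\varepsilon^2$, together with the Schatten-norm inequality of step 3. If all $\alpha_w\le c_1\varepsilon$, we obtain
$$\langle s_x^+s_y^-\rangle\le2\exp\Big[\varphi_x-\varphi_y+\beta(\rho_*^2+4\varepsilon)\sum_e(\cosh\nabla_e\varphi-1)\Big].$$

Take $\varphi=\eta(\psi_y-\psi_x)$, with $\psi_x(w)=\log_+[r/(3+3|w-x|_2)]$. Then
$$\varphi_y-\varphi_x=2\eta\log r+O(\eta),\qquad\sum_e(\nabla_e\varphi)^2=4\pi\eta^2\log r+O(\eta^2).$$
As $\eta$ is small, the exponent is at most $-(1-C\varepsilon)\eta\log r+O(\eta)$. This completes Theorem 2.

*High temperature.* Every world-line configuration contributing to $\langle s_x^+s_y^-\rangle$ has a hop on each edge of some self-avoiding path from $x$ to $y$. By Hölder's inequality, a given path of length $k$ contributes at most $2(2\beta)^k$. Hence
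$$\langle s_x^+s_y^-\rangle\le2\sum_{k\ge r}(2z\beta)^k,$$
which decays exponentially for $2z\beta<1$.

*Proof of the Proposition.* The Gibbs state minimises the zero-field free energy among states of the same magnetisation. In the unrotated frame,
$$\langle\mathbf s_x\cdot\mathbf s_y\rangle=\tfrac12\langle|\mathbf s_x+\mathbf s_y|^2\rangle-\langle\mathbf s_x^2\rangle\ge2\mu^2-\langle\sigma_x^2\rangle-1/N.$$
By subadditivity, the entropy per site is at most $2N\langle\mathfrak s(\sigma_x)\rangle+O(\log N)$. The free energy per site, in the units of $h$, is therefore at least $z\mu^2+\langle w(\sigma_x)\rangle-o(1)$. The product state of atoms with polarisation $\mu$ has free energy $z\mu^2+w(\mu)$. Thus
$$\langle w(\sigma_x)\rangle\le w(\mu)+o(1),\qquad\langle\sigma_x\rangle\ge\mu.$$

The function $w$ is minimal at $\sigma_*$ and strictly convex on $[\sigma_*,1]$. For $\mu\ge\sigma_*$, its tangent at $\mu$ has nonnegative slope and lies strictly below $w$ elsewhere. Hence $\sigma_x\to\mu$ in probability, and
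$$|\Gamma(x,y)|/N^2\le\langle|\mathbf s_x^\perp|^2\rangle\le\langle\sigma_x^2\rangle-\mu^2+1/N\to0.\qquad∎$$

---

**References**

[1] A. Koetsier, F. van Liere and H. T. C. Stoof, arXiv:0908.0236.

[2] A. Cuccoli, T. Roscilde, R. Vaia and P. Verrucchi, arXiv:cond-mat/0302440.

[3] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

[4] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.

[5] A. Mishra and A. Senthilkumar, arXiv:2612.23527.

[6] M. Biskup, L. Chayes and S. Starr, Commun. Math. Phys. **269**, 611 (2007).

[7] OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet* and *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprints, github.com/openai/math (2026).

[8] J. Fröhlich and T. Spencer, Commun. Math. Phys. **81**, 527 (1981).

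[9] P. Dario and C. Garban, arXiv:2311.16546; P. Dario, D. van Engelenburg and C. Garban, arXiv:2604.24743.

[10] C. Garban and N. de Montgolfier, arXiv:2610.16824.

[11] E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973). With the other spins left quantum, both bounds are Jensen's trace inequality; see F. Hansen and G. K. Pedersen, Bull. London Math. Soc. **35**, 553 (2003).

[12] O. Regev and N. Stephens-Davidowitz, SIAM J. Discrete Math. **31**, 749 (2017).

[13] M. Aizenman, M. Harel, R. Peled and J. Shapiro, arXiv:2110.09498.

[14] D. E. Amos, Math. Comp. **28**, 239 (1974).

[15] E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018); C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

[16] I. Benjamini, R. Pemantle and Y. Peres, arXiv:math/9701227, Theorem 1.1 and Lemma 3.1.

[17] H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Math. **1180** (1986), Lemma 2.23; Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).

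[18] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977); T. Koma and H. Tasaki, Phys. Rev. Lett. **68**, 3248 (1992).
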